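# A KAM THEOREM FOR THE NONLINEAR WAVE EQUATION IN A BALL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the autonomous nonlinear Klein–Gordon equation in the unit ball of $\mathbf R^d$, $d\ge2$, with Dirichlet conditions, has smooth quasi-periodic solutions with any number of frequencies. The solutions need not be radial. The mass is fixed outside a null set, and the only parameters are the amplitudes. The invariant tori bifurcate from any finite set of modes which are simple in their symmetry class and satisfy a twist condition. We apply the result to the cubic Klein–Gordon equation, to the sine-Gordon equation and to generic $x$-dependent nonlinearities.

## 1 Introduction

Around 1990 Kuksin [Kuk87] and Wayne [Way90] (see also [Pös96]) extended KAM theory to PDEs, showing in particular that nonlinear strings have quasi-periodic motions close to superpositions of finitely many linear modes. We prove the corresponding statement for the circular membrane and, more generally, for
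$$u_{tt}-\Delta u+\mu u+f(x,u)=0\ \text{ in }B,\qquad u=0\ \text{ on }\partial B,\tag{1}$$
where $B$ is the unit ball of $\mathbf R^d$, $d\ge2$, $\mu>0$ and $f=a(x)u^3+O(u^4)$.

A quasi-periodic solution has the form $u(\omega t,x)$, where $u(\varphi,x)$, $\varphi\in\mathbf T^n$, solves
$$F(u,\omega):=(\omega\cdot\partial_\varphi)^2u-\Delta u+\mu u+f(x,u)=0 .\tag{2}$$
The usual procedure is to construct approximate invariant tori whose frequencies vary with the amplitudes, and to correct them by Newton's method. This requires inverting a perturbation of the operator with eigenvalues $\mu+j_{\nu,i}^2-(\omega\cdot l)^2$, where $j_{\nu,i}$ is the $i$-th positive zero of the Bessel function $J_\nu$.

There are two obstacles. First, the squares of the Bessel zeros are not the values of a quadratic form on a lattice, so the arithmetic which separates the small divisors on tori and spheres is not available. Second, the equation is autonomous. The frequency is therefore confined to a small neighbourhood of the linear one, and it can be moved only by changing the perturbation at a comparable rate. The monotonicity of the eigenvalues used in forced problems is then lost.

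We first remove the directions tangent to the tori, as in [LGJV05, BB15]. The remaining operator is studied by a multiscale analysis with a frequency shift $\theta$ and elimination of double resonances, as in [FSW90, Bou98, Bou05]. The main point is that every sufficiently accurate quasimode has a definite Krein sign, and that this property passes from one scale to the next. It replaces monotonicity: the measure estimates for resonances follow from a Gram matrix argument. We need neither reducibility, nor Cartan estimates, nor decay of matrix elements in the radial index.

At high energy the induction is started by a separation property of the Bessel zeros. For the disk and two frequencies such a property was proved by Dong [Don26, Theorem 3.1]. Our Lemma 3.2 has the same three steps and covers all $n$ and $d$. It requires nonlinear Diophantine conditions on the frequency, and we show that the linear frequencies satisfy them for almost every mass.

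We then apply the theorem to nonlinearities with constant $a\neq0$, for modes with arbitrarily prescribed angular degrees, and to generic $a(x)$, for arbitrary axisymmetric modes.

In dimension $d\geq2$, quasi-periodic solutions have been constructed on tori (see e.g. [Bou98, Bou05, EK10, BB12, Wan16, BB20]) and on spheres and homogeneous spaces [BCP15, GP16]. In balls there are results on radial periodic solutions (see [WJ17] and its references) and on rotating waves [Küb23]. For closed manifolds with globally integrable geodesic flow there are long time stability results [BFLM24]. The closest works are [BB20], on the autonomous wave equation on $\mathbf T^d$, and [Don26], on the disk with a small external force having two frequencies. The solutions obtained here are free oscillations, and both $d$ and the number of frequencies are arbitrary. We do not study their stability.

## 2 Main result

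Let $f=a(x)u^3+O(u^4)$ be real analytic near $\overline B\times\{0\}$. Fix a closed subgroup $G\subset O(d)$, possibly trivial, which leaves $f$ invariant. *All functions of $x$ are understood to be $G$-invariant.*

A function has *degree* $m\geq 0$ if its restriction to each sphere $|x|=r$ is a spherical harmonic of degree $m$. The Dirichlet Laplacian preserves the degree. In each degree $m$ which occurs, the eigenvalues of $-\Delta$ are $j_{\nu,i}^2$, $i\ge1$, with $\nu=m+d/2-1$. Put $\Omega=(-\Delta+\mu)^{1/2}\ge1$.

Fix real normalized eigenfunctions $\Psi_1,\dots,\Psi_n$ of $-\Delta$ whose eigenvalues $z_1^2,\dots,z_n^2$ are distinct and simple among $G$-invariant functions. Put
$$\lambda(z)=\sqrt{z^2+\mu},\qquad \omega^0=(\lambda(z_1),\dots,\lambda(z_n)),\qquad u^1=\sum_b\sqrt{\xi_b}\,\Psi_b(x)\cos\varphi_b,\quad \xi\in[1,2]^n .$$
Let $\mathcal Z$ consist of $0$ and of the square roots of the remaining eigenvalues.

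Integer vectors are measured in the $\ell^1$ norm, and $R$ denotes a positive integer. For $v=(l,p,q)\in\mathbf Z^n\times\mathbf Z\times\mathbf Z$ let
$$g_v(\alpha)=(\omega\cdot l)\sin\alpha-p\alpha-\pi q .$$
Define $\delta_R(\omega)$ as the minimum of the quantities
$$|\omega\cdot l-p|\ \ \big((l,p)\ne0\big),\qquad |g_v(\alpha)|+|g_v'(\alpha)|\ \ (v\neq0),\qquad |g_v(\alpha)|+|g_w(\alpha)|\ \ (v\wedge w\neq0)\tag{3}$$
over all integer vectors of norm at most $R$ and all $\alpha\in[1/R,\pi/2]$. We assume that the following holds for some $\tau_0>0$.

- **(T)** The matrix $A_{bc}=(2-\delta_{bc})\int_Ba\,\Psi_b^2\Psi_c^2\,dx$ is invertible.
- **(NR)** For all large $R$, all $|l|\le R$ and all $z,z'\in\mathcal Z\cap[0,R]$, the numbers
$$|\omega^0\cdot l+\lambda(z)|,\qquad|\omega^0\cdot l+\lambda(z)+\lambda(z')|,\qquad|\omega^0\cdot l+\lambda(z)-\lambda(z')|\tag{4}$$
are at least $R^{-\tau_0}$, the last one only for $l\neq0$.
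- **(D)** For all large $R$ one has $\delta_R(\omega^0)\ge R^{-\tau_0}$.

**Remark 2.1.** Conditions (NR) and (D) do not involve $f$. The value $z=0$ does not correspond to an eigenvalue; it is included for use in Section 3.1.

Write $u=\sum u_{l,m}(x)e^{il\cdot\varphi}$, with $u_{l,m}$ of degree $m$, and define
$$\|u\|_\beta=\sum_{l,m}(1+m)e^{\beta(|l|+m)}\|u_{l,m}\|_{H^d(B)},\qquad \|u\|^*_\beta=\|(1+|l|)^3\Omega^2u\|_\beta .$$
The second norm is used for functions vanishing on $\partial B$. The degree projections are orthogonal for the rotation invariant norm of $H^d$. A product of functions of degrees $m,m'$ contains only degrees between $|m-m'|$ and $m+m'$. Hence $\|uv\|_\beta\le C\|u\|_\beta\|v\|_\beta$, uniformly in $\beta\ge0$.

**Proposition 2.1.** *Assume (NR, D). There is $\beta_*>0$ such that $F$ is analytic near $u=0$ from $\|\cdot\|^*_\beta$ to $\|\cdot\|_\beta$, uniformly in $0\le\beta\le\beta_*$. For every $k$ and small $\varepsilon>0$ there is a pair $(u_0,\omega_0)$, holomorphic in the complex $1/4$-neighbourhood of $[1,2]^n$, real for real $\xi$ and even in $\varphi$, such that*
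$$\|F(u_0,\omega_0)\|_{\beta_*}\le\varepsilon^k,\qquad\|u_0-\varepsilon u^1\|^*_{\beta_*}+|\omega_0-\omega^0-\varepsilon^2A'\xi|\le C\varepsilon^3,$$
*where $A'=\frac38\,{\rm diag}(1/\omega^0_b)A$.*

The proof is given in the Appendix. We next show that the nonresonance assumptions are typical.

**Proposition 2.2.** *(i) Conditions (NR, D) hold for almost every $\mu>0$.*

*(ii) For every $\mu>0$ and every $k$ there is $\tau$ such that, for large $R$, the set $\{|\omega-\omega^0|\le1:\ \delta_R(\omega)<3R^{-\tau}\}$ has measure at most $R^{-k}$.*

**Proof.** The globally subanalytic sets, called definable below, form a polynomially bounded o-minimal structure [vdD86, vdDM96]. They include the semialgebraic sets and the graph of $\sin$ on $[0,\pi/2]$, and they are stable under Boolean operations and projections. We use the following standard consequences:

- the members of a definable family of subsets of $\mathbf R$ have boundedly many components;
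- definable selections exist, and definable functions of one variable are piecewise $C^1$;
- a positive definable function of $t$ exceeds some power $t^{-\tau}$ for large $t$.

Let $I\subset(0,\infty)$ be a compact interval and $\mathcal P$ a closed definable set. Let $h\ge0$ be continuous and definable on $\mathcal P\times I$, and suppose that each $h(\zeta,\cdot)$ has finitely many zeros. We claim that for every integer $k$ there is $\tau$ with
$$|\{\mu\in I:\ h(\zeta,\mu)<t^{-\tau}\}|\le t^{-k}\qquad\text{for }|\zeta|\le t,\ t\text{ large}.\tag{5}$$
Indeed, minimize $\max_{I'}h(\zeta,\cdot)$ over $|\zeta|\le t$ and over the closed intervals $I'\subset I$ of length $t^{-k-1}$. By compactness this gives a positive definable function of $t$, which exceeds $t^{-\tau}$. So each of the boundedly many components of the set in (5) has length at most $t^{-k-1}$, and (5) follows.

We apply (5) to the functions (3), minimized over $1/t'\le\alpha\le\pi/2$, with $\omega=y+\omega^0(\mu)$. We also apply it to the functions (4). All parameters are now real. The vector $y$ lies in a compact box, and $t'\ge1$. Each condition "$\neq0$" is replaced by "has norm $\geq1$". The numbers $z,z'\ge0$ stay at a fixed positive distance from the $z_b$.

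We must check that the zeros are finite in number. The functions $1$ and $\sqrt{z^2+\mu}$, for distinct $z\geq0$, are linearly independent, because their branch points differ. This settles (4) and the first function in (3).

If one of the other two functions had infinitely many zeros, it would vanish on an interval, at a point $\alpha(\mu)$ of class $C^1$.

Suppose $g_v=g_v'=0$ there. Differentiating $g_v=0$ in $\mu$ gives $\partial_\mu\omega\cdot l=0$. Hence $l=0$, and then $p=q=0$, a contradiction.

Suppose instead $g_v=g_w=0$. The span of $v,w$ contains no vector $(l,0,0)$ with $l\ne0$, since $\omega\cdot l\not\equiv0$. So it contains vectors $(l_1,1,0)$ and $(l_2,0,1/\pi)$, and
$$(\omega\cdot l_1)\sin\alpha=\alpha,\qquad(\omega\cdot l_2)\sin\alpha=1 .$$
Then $l_2\neq0$, so $\alpha$ is not constant, and both $\alpha$ and $\sin\alpha$ are semialgebraic in $\mu$. This would make the sine semialgebraic on an interval, which is false.

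For given $R$ there are at most $R^C$ choices of the discrete parameters. Taking $y=0$, (5) and the Borel–Cantelli lemma give (i). For (ii), choose the box so large that it contains $\omega-\omega^0(\mu')$ for all $\mu'\in I$ and all $\omega$ under consideration. Then integrate (5) in $y$ and use Fubini's theorem. $\square$

**Theorem 2.1.** *Assume (T, NR, D). For small $\varepsilon>0$ there is a compact set $\mathcal C_\varepsilon\subset[1,2]^n$, of measure at least $1-\varepsilon$, with the following property. For each $\xi\in\mathcal C_\varepsilon$ there are a Diophantine vector $\omega$ and a real function $u\in C^\infty(\mathbf T^n\times\overline B)$ such that $u(\omega t,x)$ solves (1) and*
$$\|u-\varepsilon u^1\|^*_0+|\omega-\omega^0-\varepsilon^2A'\xi|\le C\varepsilon^3 .$$
*The map $\xi\mapsto\omega$ is bi-Lipschitz.*

Combining this with Proposition 2.2 we obtain

**Corollary 2.1.** *Fix $\Psi_1,\dots,\Psi_n$. For almost every $\mu>0$ and every $f$ satisfying (T), equation (1) has smooth invariant $n$-dimensional tori accumulating at the origin, filled by the solutions*
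$$\varepsilon\sum_b\sqrt{\xi_b}\,\Psi_b(x)\cos(\omega_bt+\varphi_b)+O(\varepsilon^3).$$
*Their frequency vectors form a set of positive measure in $\mathbf R^n$.*

## 3 Proof of Theorem 2.1

Fix an integer $\tau\ge\tau_0+1$ for which Proposition 2.2(ii) holds with $k=(2n+1)(\tau_0+1)+2$.

Let $E=L^2(B)\times L^2(B)$, complexified. Put $J(w_1,w_2)=(w_2,-w_1)$ and $\sigma=iJ$, a self-adjoint involution. The norm of $L^2(\mathbf T^n;E)=\ell^2(\mathbf Z^n;E)$ is $\|\cdot\|$.

Pairs $(l,m)$ are called *sites*, and carry the $\ell^1$ distance. Functions of the site act by multiplication, and $1_X$ is the projection on a set $X$ of sites. A subset of $\mathbf Z^n$ is identified with the set of sites above it, and $\Lambda_M=\{|l|\le M\}$.

For a function $\mathcal R(\varphi)$ with values in the operators on $E$, let $\mathcal R_{l,p}$ be the part of its $l$-th Fourier coefficient which raises the degree by $p$. Put
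$$|\mathcal R|_\beta=\sum_{l,p}e^{\beta(|l|+|p|)}\|\Omega^{1/2}\mathcal R_{l,p}\Omega^{1/2}\| .$$
For every $\beta$-Lipschitz function $\psi$ of the site,
$$\|e^\psi\mathcal Re^{-\psi}\|\le\|e^\psi\Omega^{1/2}\mathcal R\Omega^{1/2}e^{-\psi}\|\le|\mathcal R|_\beta .\tag{6}$$

### 3.1 The normal operator

Given $(u,\omega)$, write $D=\omega\cdot\partial_\varphi$ and $V=\partial_uf(x,u)$. The first order form of the linearized operator is
$$\mathcal L=JD+\Omega+\mathcal R_V,\qquad\mathcal R_V={\rm diag}(\Omega^{-1/2}V\Omega^{-1/2},0).$$
Let $U=\partial_\varphi(\Omega^{1/2}u,\Omega^{-1/2}Du)$ be the matrix whose $n$ columns are the tangent vectors of the torus. Then $\mathcal LU=\mathcal E:=(\Omega^{-1/2}\partial_\varphi F,0)$. Let $\top$ denote transposition for the bilinear pairing of $E$, at fixed $\varphi$. Leibniz's rule gives
$$\mathcal L(Uc)=JU\,Dc+\mathcal Ec,\qquad U^\top\mathcal Lw=D(U^\top Jw)+\mathcal E^\top w .\tag{7}$$

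Put $\mathcal Y=\varepsilon^{-1}(U,JU)$, $P=\mathcal Y(\mathcal Y^\top\mathcal Y)^{-1}\mathcal Y^\top$ and $\Pi=1-P$. These projections commute with $J$. Define
$$\mathcal N=\Pi\mathcal L\Pi+P(\mathcal L+\sqrt\mu-\Omega)P .$$
The second term replaces the resonant tangential oscillators by oscillators of frequency $\lambda(0)=\sqrt\mu$.

Let $E_0$ be the span of the vectors $(\Psi_b,0)$ and $(0,\Psi_b)$. Let $\widetilde\Omega$ equal $\sqrt\mu$ on $E_0$ and $\Omega$ on $E_0^\perp$. It preserves the degree and commutes with $\sigma$. Its eigenvalues are the $\lambda(z)$, $z\in\mathcal Z$.

**Lemma 3.1.** *Let $0\le\beta\le\beta_*$, and let $\kappa=\varepsilon^{-1}\|u-\varepsilon u^1\|^*_\beta+|\omega-\omega^0|$ be small. Then $\mathcal N=JD+\widetilde\Omega+\mathcal R(\varphi)$ with $|\mathcal R|_\beta\le C(\varepsilon^2+\kappa)$. The map $(u,\omega)\mapsto\mathcal R$ is holomorphic, with derivative bounded by $C\varepsilon^{-1}$.*

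**Proof.** Multiplication by a function of degree $m$ changes the degree by at most $m$. Hence $|\mathcal R_V|_\beta\le C\|V\|_\beta\le C\varepsilon^2$. Next,
$$\mathcal N=\mathcal L-P\mathcal L\Pi-\Pi\mathcal LP+P(\sqrt\mu-\Omega)P,\qquad P\mathcal L\Pi=-JP(DP)+P(\Omega+\mathcal R_V)\Pi ,$$
and $\Pi\mathcal LP$ is the transpose of $P\mathcal L\Pi$. So $\mathcal N-\mathcal L$ is multiplication by a finite rank operator.

The components of $\Omega^{3/2}\mathcal Y$ and $\Omega^{3/2}D\mathcal Y$ are summable in $E$ with the weight $e^{\beta(|l|+m)}$. For $u=\varepsilon u^1$ and $\omega=\omega^0$, the matrix $\mathcal Y^\top\mathcal Y$ is constant and diagonal, with entries $\xi_b\omega^0_b$, and $P$ is the projection on $E_0$. By a Neumann series, $\mathcal R$ is therefore a bounded holomorphic function of $(u/\varepsilon,\omega,\mathcal R_V)$ near $(u^1,\omega^0,0)$, in the norm $|\cdot|_\beta$. It vanishes at that point, and the estimates follow. $\square$

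For $\theta\in\mathbf R$ we set
$$\mathcal N(\theta)=\mathcal N+\theta\sigma=\mathcal D(\theta)+\mathcal R,\qquad\mathcal D(\theta)=\sigma(\theta+\omega\cdot l)+\widetilde\Omega .$$
This operator is symmetric when $(u,\omega)$ is real. Translation by $k\in\mathbf Z^n$ turns it into $\mathcal N(\theta+\omega\cdot k)$.

### 3.2 The singular sites

Call a site $(l,m)$ *singular* if $|\omega\cdot l|\le|\theta|/2$ and $x=|\theta+\omega\cdot l|$ satisfies $|x-\lambda|<1/\lambda$ for some eigenvalue $\lambda$ of $\Omega$ in degree $m$. A set is *$\rho$-connected* if any two of its points can be joined within the set by steps of length at most $\rho$.

**Lemma 3.2.** *Put $c_0=(\tau+2)(2\tau+7)$, and let $\rho$ be a large integer. Suppose that $|\omega-\omega^0|\le1$, that $\delta_R(\omega)\ge R^{-\tau}$ for $\rho\le R\le\rho^{c_0}$, and that $|\theta|\ge\rho^{c_0}$. Then a $\rho$-connected set of singular sites has fewer than $\rho^{c_0}$ elements.*

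**Proof.** We may assume $\theta>0$. Put $R=\rho^{\tau+2}$, so that $\theta\ge R^{2\tau+7}$. At a singular site, $|x-j|\le C/\theta$ for some zero $j$ of $J_\nu$.

*Step 1: the turning region.* We show that a singular site with $x\le(1+1/R)\nu$ has no other singular site within distance $\rho$.

The $j_{\nu,i}^2$ are the eigenvalues of the form $\int_0^1(y'^2+\nu^2r^{-2}y^2)\,r\,dr$. Hence $\partial_\nu j^2=2\nu\langle r^{-2}\rangle$, where the mean is taken in the eigenfunction and $1\le\langle r^{-2}\rangle\le j^2/\nu^2$. Thus
$$\nu/j\le\partial_\nu j\le j/\nu .$$
In particular $j_{\nu,i}/\nu\geq1$ is nonincreasing in $\nu$.

Suppose there were two such neighbouring sites, with orders $\nu\le\nu'$ and zeros $j=j_{\nu,i}$ and $j'$. Both ratios $j/\nu$ and $j'/\nu'$ are at most $1+2/R$. Therefore
$$j_{\nu',i}-j=\nu'-\nu+O(\rho/R).$$
The zeros $j_{\nu',i}$ and $j'$ lie in $[\nu',(1+2/R)\nu']$ and differ by $O(\rho)$. Now $y=\sqrt x\,J_\nu(x)$ solves
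$$y''+\Big(1-\frac{\nu^2}{x^2}+\frac1{4x^2}\Big)y=0 .\tag{8}$$
For the order $\nu'$ the coefficient is at most $5/R$ on this interval. By Sturm's theorem the zeros there are at least $\pi\sqrt{R/5}\gg\rho$ apart. So $j'=j_{\nu',i}$, and
$$|\omega\cdot(l'-l)-(m'-m)|\le C\rho/R<\rho^{-\tau}.$$
This contradicts the bound on $\delta_\rho$.

*Step 2: collinearity.* Suppose there is a $\rho$-connected set of $R^{\tau+2}$ singular sites. By Step 1 its image in the $(\nu,x)$ plane lies in the convex region $x\ge(1+1/R)\nu$. In that region put
$$\alpha=\arccos(\nu/x)\in[1/R,\pi/2],\qquad\Phi(\nu,x)=\sqrt{x^2-\nu^2}-\nu\alpha .$$
Direct differentiation gives
$$d\Phi=\sin\alpha\,dx-\alpha\,d\nu,\qquad d^2\Phi=\frac{(\cos\alpha\,dx-d\nu)^2}{x\sin\alpha}.\tag{9}$$

Apply the Liouville–Green theorem [Olv74, Ch. 6, Theorem 2.2] to (8) on $[j,\infty)$, with $b=1-\nu^2/x^2\geq c/R$. It gives solutions $b^{-1/4}e^{\pm i\Phi}$ up to a relative error at most $e^{\mathcal V}-1$, where
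$$\mathcal V=\int_j^\infty\Big|b^{-1/4}(b^{-1/4})''+\frac{b^{-1/2}}{4x^2}\Big|\,dx\le CR^{5/2}/\theta .$$
The asymptotics at infinity identify the phase of $J_\nu$ as that of $\cos(\Phi-\pi/4)$. So to each of our sites we can attach an integer $i$ such that
$$h:=\Phi(\nu,x)+\pi/4-\pi i\qquad\text{satisfies}\qquad|h|\le R^3/\theta .$$

Let $v$ be the increment of $(l,m,i)$ between two sites at distance at most $\rho$. By (9) and the mean value theorem, $|v|\le C\rho$, and $|g_v(\alpha)|\le2R^3/\theta$ at an intermediate point. On the convex hull of the whole set, $\alpha$ varies by at most $C\rho R^{\tau+3}/\theta$. Hence $|g_v(\alpha)|\le R^{-\tau}/4$ on the whole hull.

Since $\delta_R\ge R^{-\tau}$, all these increments are parallel. They are thus multiples of one primitive vector $v_0$. On the hull $|g_{v_0}|\le R^{-\tau}/4$, and therefore $|g'_{v_0}|\ge R^{-\tau}/2$.

*Step 3: curvature.* The triples $(l,m,i)$ lie on a line with direction $v_0$, at distinct integer values of its parameter $t$. By (9), $h''(t)\ge R^{-2\tau}/(8\theta)$ between them. For three of these values $t_1<t_2<t_3$, convexity gives
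$$(t_2-t_1)(t_3-t_2)\le32R^{2\tau+3}.$$
But we can choose both factors at least $R^{\tau+2}/3$. This is a contradiction for large $\rho$. $\square$

### 3.3 The iteration

Section 3.6 provides a constant $C_1\geq2$ depending only on $d$, $\mu$ and the chosen modes. Put
$$c_1=1+3\log C_1,\qquad c_2=(c_0+2)(c_1+2),\qquad K=100C_1 ,$$
and define
$$L_0=100\log(1/\varepsilon),\qquad L_{s+1}=L_s^{c_2+1},\qquad T_s=e^{L_s},\qquad\eta_s=T_s^{-1/2},$$
$$\beta_s=L_s^{-c_1},\qquad M_s=L_s^{c_2},\qquad N_s=M_{s+1}^3,\qquad r_0=1/4,\qquad r_{s+1}=T_s^{-6}.$$
Constants $C$ do not depend on $s$ or $\varepsilon$. Note that $\varepsilon^{-1}\le T_s^{1/100}$ and $\beta_{s+1}\le1/(2M_s)$. For small $\varepsilon$, any fixed power of $N_s$ is smaller than any fixed positive power of $T_s$, uniformly in $s$.

**Lemma 3.3.** *There are sets $[1,2]^n=\mathcal O_0\supset\mathcal O_1\supset\cdots$, where $\mathcal O_s$ is a finite union of closed cubes with sides comparable to $r_s$ and mutual distances at least $r_s^2$. On the complex $r_s$-neighbourhood of each cube there is a holomorphic pair $(u_s,\omega_s)$, real for real $\xi$ and even in $\varphi$, with $\|F(u_s,\omega_s)\|_{\beta_s}\le T_s^{-K}$. For $s\geq1$,*
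$$\|u_s-u_{s-1}\|^*_{\beta_s}+|\omega_s-\omega_{s-1}|\le T_{s-1}^{-K/2},\qquad|\mathcal O_{s-1}\setminus\mathcal O_s|\le C\varepsilon/L_{s-1}.\tag{10}$$

Stage $0$ is Proposition 2.1 with $k\geq100K$. Suppose that stage $s$ has been reached, and let $\mathcal N_s(\theta)$ and $\mathcal R_s$ be the corresponding operators. Lemma 3.1, (10) and Cauchy's estimates give, on $\mathcal O_s$,
$$|\mathcal R_s|_{\beta_s}+\|\partial_\xi\mathcal R_s\|\le C\varepsilon^2,\qquad\partial_\xi\omega_s=\varepsilon^2A'+O(\varepsilon^3),\qquad\|\partial^2_\xi\mathcal R_s\|+|\partial_\xi^2\omega_s|\le C,\tag{11}$$
and, for $s\geq1$,
$$N_{s-1}|\omega_s-\omega_{s-1}|+|\mathcal R_s-\mathcal R_{s-1}|_{\beta_s}\le T_{s-1}^{-4}.\tag{12}$$

Two points which first fall into different cubes at stage $j+1$ are at least $T_j^{-12}$ apart, while the later corrections are $O(T_j^{-K/2})$. Hence
$$\omega_s-\varepsilon^2A'\xi\quad\text{has Lipschitz constant }O(\varepsilon^3)\text{ on the whole of }\mathcal O_s.\tag{13}$$

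We now prove Lemmas 3.4–3.7 at stage $s$, assuming them at the earlier stages, and then construct stage $s+1$. The index $s$ is mostly omitted.

### 3.4 The linear estimates

In this subsection $\xi\in\mathcal O_s$, and vectors $w$ have finite support in $l$ and values in the domain of $\Omega$. An *$(M',\eta')$-quasimode at $\theta$* is a vector supported in $\Lambda_{M'}$ with $\|\mathcal N(\theta)w\|<\eta'\|w\|$. We call $\theta$ *resonant* at stage $s$ if $\mathcal N_s$ has an $(M_s,\eta_s)$-quasimode at $\theta$.

At stage $0$ we use the following observation. Let $|\theta|\le M_0^3$.

$(*)$ *The eigenvectors of $\mathcal D(\theta)$ in $\Lambda_{M_0^2}$ with eigenvalue in $(-\varepsilon,\varepsilon)$ all have the same $l$ and the same value of $\sigma$.*

Otherwise, by subtraction, the second or third number in (4) would be $O(\varepsilon)$ with $R\le CM_0^3$. This contradicts (NR), since $M_0$ is a power of $L_0$.

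**Lemma 3.4.** *If $|\theta|\le N^2$ and $\theta$ is not resonant, then for every $w$*
$$\|1_{\{l=0\}}w\|\le T\|1_{\Lambda_M}\mathcal N(\theta)w\|+T^{-1}\|e^{-|l|/M}w\| .\tag{14}$$

We first record a consequence. Let $|\theta|\le N$, and let $X\subset\Lambda_N$ be a set of $l$ for which $\theta+\omega\cdot l$ is not resonant. Let $\psi(l)$ be $1/(2M)$-Lipschitz. Translate (14) to each point of $X$, multiply by $e^\psi$, square and sum. This costs a factor $CM^{n/2}$, so
$$\|1_Xe^\psi w\|\le\tfrac12T^2\|1_{X+\Lambda_M}e^\psi\mathcal N(\theta)w\|+\tfrac14\|e^\psi w\| .\tag{15}$$

**Proof of Lemma 3.4.** Put $\rho=\lceil4L/\beta\rceil$, so that $(10\rho)^{c_0+1}\le M/10$. We first find a set of sites $Y\subset\Lambda_{M/2}$ whose $10\rho$-connected components have diameter at most $M/10$ in $l$, and such that $X=\Lambda_{M/2}\setminus Y$ satisfies
$$\|1_Xe^\psi\Theta w\|\le T^{1/3}\|1_{\Lambda_M}e^\psi\mathcal N(\theta)w\|+\tfrac12\|e^\psi\Theta w\|\tag{16}$$
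for $\beta$-Lipschitz $\psi$. In case (a) below, $\Theta=\Omega^{-1/2}$. In cases (b) and (c), $\Theta=1$, and $Y$ and $\psi$ depend on $l$ only.

(a) *$|\theta|\ge M^2$.* Let $Y$ be the set of singular sites in $\Lambda_{M/2}$. Lemma 3.2 applies with $10\rho$ in place of $\rho$. Its hypothesis on $\delta_R$ follows from (D) if $s=0$, and otherwise from (12) and Lemma 3.6(i) at stage $s-1$. On $X$ one has
$$\|\Theta\mathcal D^{-1}\Theta\|\le1,\qquad\|\Theta\mathcal D^{-1}\|\le C|\theta|^{1/2}.$$
So (16) follows from $\mathcal Dw=\mathcal Nw-\mathcal Rw$, (6) and (11).

(b) *$|\theta|<M^2$ and $s=0$.* Let $Y$ be the set of $l\in\Lambda_{M/2}$ at which $\mathcal D$ has an eigenvalue in $(-\varepsilon,\varepsilon)$. By $(*)$ it has at most one point. On $X$ one has $\|\mathcal D^{-1}\|\le\varepsilon^{-1}$, and (16) follows as before.

(c) *$|\theta|<M^2$ and $s\ge1$.* Let $Y$ be the set of $l\in\Lambda_{M/2}$ such that $\theta+\omega_{s-1}\cdot l$ is resonant at stage $s-1$. By Lemma 3.6(ii) at that stage, its diameter is less than $M_{s-1}L_{s-1}\leq M/10$. Now (16) follows from (15) at stage $s-1$ and from (12).

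Suppose that (14) fails. After normalization,
$$\|1_{\{l=0\}}w\|=1,\qquad\|1_{\Lambda_M}\mathcal Nw\|<T^{-1},\qquad\|e^{-|l|/M}w\|<T .$$
Use (16) with
$$\psi=-|l|/M-\tfrac\beta2\big(\rho-{\rm dist}(\cdot,X^c)\big)_+ .$$
On $X^c$ one has $e^\psi\le T^{-2}e^{-|l|/M}$. Hence $\|e^\psi\Theta w\|\le4T^{-2/3}$, and
$$\|1_Z\Theta w\|\le CT^{-2/3},\qquad Z=\{{\rm dist}(\cdot,X^c)\ge\rho\}.\tag{17}$$

Let $S_0$ be the union of $\{l=0\}$ and of the components of $Y$ which come within distance $10\rho$ of it. Every other point of $Y$ is farther than $10\rho$ from $S_0$. Let $S\subset\Lambda_{M/4}$ be the $5\rho$-neighbourhood of $S_0$. If two sites are at distance at most $\rho$ and only one is in $S$, then both are in $Z$.

Split $\mathcal R=\mathcal R'+\mathcal R''$, where $\mathcal R'$ contains the terms with $|l|+|p|\le\rho$. Then $[\mathcal R',1_S]=[\mathcal R',1_S]1_Z$, so (17) gives $\|[\mathcal R',1_S]w\|\le CT^{-2/3}$. Moreover $|\mathcal R''|_{\beta/2}\le T^{-2}$, so (6) gives $\|[\mathcal R'',1_S]w\|\le CT^{-1}$. Since $1_S$ commutes with $\mathcal D$,
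$$\|\mathcal N1_Sw\|\le CT^{-2/3}<\eta\le\eta\|1_Sw\| .$$
Thus $\theta$ is resonant. $\square$

**Lemma 3.5.** *Every $(M^2,2\eta)$-quasimode, at any $\theta\in\mathbf R$, satisfies $|\langle\sigma w,w\rangle|\ge\frac12\|w\|^2$.*

**Proof.** Let $\|w\|=1$. We prove the lower bound $\frac9{10}-C\sum_{j<s}T_j^{-1}$. Note that $\|\mathcal Dw\|\le C\varepsilon^2$.

If $|\theta|\ge M^3$, then $\mathcal D\ge|\theta|/2$ on the subspace $\sigma={\rm sign}\,\theta$ over $\Lambda_{M^2}$. So $w$ is $O(\varepsilon^2)$-close to the other eigenspace of $\sigma$.

If $|\theta|<M^3$ and $s=0$, then $w$ is $O(\varepsilon)$-close to the span of the eigenvectors in $(*)$. This span lies in one eigenspace of $\sigma$.

Now let $|\theta|<M^3$ and $s\ge1$, and let primes refer to stage $s-1$. By (12), $\|\mathcal N'(\theta)w\|\le2T'^{-4}$. Let $Y$ be the set of $l\in\Lambda_{M^2}$ for which $\theta+\omega'\cdot l$ is resonant at stage $s-1$. It is not empty, by (15) with $\psi=0$. By Lemma 3.6(ii) its diameter is less than $M'L'$. Fix $l_*\in Y$.

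Apply (15) at stage $s-1$ with $X=\Lambda_{M^2}\setminus Y$ and
$$\psi=-\big(2M'L'-{\rm dist}(l,Y)\big)_+/(2M').$$
This gives $\|e^\psi w\|\le2/T'$. So the part of $w$ outside $l_*+\Lambda_{3M'L'}$ has norm at most $2/T'$.

Let $Q$ be the projection on $l_*+\Lambda_{4M'L'}$. The commutator $[\mathcal R_{s-1},Q]$ is bounded, and on vectors supported in $l_*+\Lambda_{3M'L'}$ its norm is at most $e^{-\beta'M'L'}\le1/T'$. Hence
$$\|w-Qw\|+\|\mathcal N'(\theta)Qw\|\le C/T' .$$
After translation, $Qw$ is an $(M'^2,2\eta')$-quasimode of $\mathcal N'$. The bound at stage $s-1$ concludes the proof. $\square$

### 3.5 The choice of the amplitudes

**Lemma 3.6.** *There is a set $\mathcal O_{s+1}\subset\mathcal O_s$, with the geometry and the measure required in Lemma 3.3, on which the following holds.*

*(i) $\delta_R(\omega_s)\ge2R^{-\tau}$ for $L\le R\le N$.*

*(ii) If $ML\le|k|\le N$, then $\omega_s\cdot k$ is not resonant, and there is no $|\theta|\le N^2$ such that $\theta$ and $\theta+\omega_s\cdot k$ are both resonant.*

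**Proof.** We estimate the set where these properties fail, with $3R^{-\tau}$ in place of $2R^{-\tau}$ and $2\eta$ in place of $\eta$.

The function $\delta_R$ is $CR$-Lipschitz. So (D) implies (i) when $R^{\tau_0+1}\le1/\varepsilon$. For larger $R$, (13), (T) and the choice of $\tau$ show that the excluded measure is at most
$$C\varepsilon^{-2n}R^{-(2n+1)(\tau_0+1)-2}\le C\varepsilon R^{-2}.$$
The sum over $R\ge L$ is at most $C\varepsilon/L$.

Consider now the double resonances for a fixed $k$. By (11) and (T) there is a coordinate direction in which the derivative of $\omega\cdot k$ has modulus at least $c\varepsilon^2|k|$. Take a segment in that direction, contained in one cube, of length at most $\eta^{1/2}$. Let $t\geq0$ be its length parameter.

Let $\mathcal N^M(\theta)$ be the compression of $\mathcal N(\theta)$ to $\Lambda_M$. The symmetric operator
$$\mathcal K(t)=\mathcal N^M(\theta)\otimes\sigma-\sigma\otimes\mathcal N^M(\theta+\omega\cdot k)$$
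does not depend on $\theta$. By (11), in operator norm,
$$\mathcal K(t)=\mathcal K(0)+t\mathcal K_1+O(N\eta),\qquad\mathcal K_1=-(\partial_t\omega\cdot k)\,\sigma\otimes\sigma+O(\varepsilon^2M).$$

Suppose that at $t$ there are unit $(M,2\eta)$-quasimodes $w$ at $\theta$ and $w'$ at $\theta+\omega\cdot k$. Put $W_t=w\otimes w'$. Then $\|(\mathcal K(0)+t\mathcal K_1)W_t\|\le CN\eta$. Lemma 3.5 and $|k|\ge ML$ give the first of the following inequalities, and the symmetry of $\mathcal K(0)$ and $\mathcal K_1$ gives the second:
$$|\langle\mathcal K_1W_t,W_t\rangle|\ge\varepsilon^2,\qquad|t-t'|\,|\langle\mathcal K_1W_t,W_{t'}\rangle|\le CN\eta .\tag{18}$$

For $|\theta_0|\le N^2$, let $H$ be the tensor product of the spectral subspaces, for $[-1,1]$, of $\mathcal N^M(\theta_0)$ and $\mathcal N^M(\theta_0+\omega\cdot k)$ at $t=0$. By min-max and Weyl's bound, $\dim H<N^{C_2}$ for a constant $C_2$.

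Put $h=\varepsilon^2N^{-C_2-2}$, which is much larger than $N\eta^{1/4}$. Restrict attention to double resonances with $\theta\in[\theta_0,\theta_0+h]$. Then every $W_t$ is within $Ch$ of $H$.

Suppose there were $\dim H+1$ such values of $t$ with mutual distances at least $\eta^{3/4}$. Project the vectors $W_t$ on $H$, and form their Gram matrix for the form $\langle\mathcal K_1\cdot,\cdot\rangle$. By (18) and $\|\mathcal K_1\|\le CN$, its diagonal entries have modulus at least $\varepsilon^2/2$, and the other entries are $O(Nh)$. The matrix is strictly diagonally dominant, hence invertible. This is impossible, since its rank is at most $\dim H$.

So the bad values of $t$ have measure at most $2N^{C_2}\eta^{3/4}$. There are $O(N^2/h)$ intervals of $\theta$, $O(N^n)$ values of $k$, and $O(\eta^{-1/2})$ segments per unit length; here we use $r_s\gg\eta^{1/2}$. By Fubini's theorem the excluded measure is at most
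$$N^C\varepsilon^{-2}\eta^{1/4}\le T^{-1/10}.$$
The resonances at $\omega\cdot k$ are treated in the same way, with $\mathcal K(t)=\mathcal N^M(\omega\cdot k)$ and $W_t=w$.

Finally, divide the cubes into equal subcubes with sides between $r_{s+1}/2$ and $r_{s+1}$. Discard those containing a point where (i) or (ii) fails. Since $r_{s+1}=T^{-6}$, a discarded subcube lies entirely in the set just estimated. From each remaining subcube remove a boundary layer of width $r_{s+1}^2$. This costs a further measure $O(r_{s+1})$. $\square$

**Lemma 3.7.** *Let $\xi\in\mathcal O_{s+1}$ and $0\le\beta\le1/(2M)$. For $w$ supported in $\Lambda_N$,*
$$\|e^{-\beta|l|}w\|\le T^2\|e^{-\beta|l|}\mathcal N_s(0)w\| .$$

**Proof.** By (15) it suffices to show that $\omega\cdot k$ is not resonant for $|k|\le N$. For $|k|\ge ML$ this is Lemma 3.6(ii). A resonance with $|k|<ML$ would give, by translation, a $(2ML,\eta)$-quasimode at $\theta=0$. For $s=0$ this is excluded by the bound on the first number in (4). For $s\ge1$ it is excluded by (12) and the present lemma at stage $s-1$, with $\beta=0$. $\square$

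### 3.6 The Newton step

Fix a cube of $\mathcal O_{s+1}$, with centre $\xi_0$. All functions of $\xi$ below are holomorphic on its complex $r_{s+1}$-neighbourhood.

**Lemma 3.8.** *Let $C_1\beta_{s+1}\le\beta\le1/(2M)$ and $T_{s+1}^{-K}\le\gamma\le T^{-K}$. Let $(u,\omega)$ be even in $\varphi$ and real for real $\xi$, with*
$$\|u-u_s\|^*_\beta+|\omega-\omega_s|\le T^{-K/2},\qquad\|F(u,\omega)\|_\beta\le\gamma .$$
*Then there is $(h,\hat\omega)$, with the same symmetries, such that*
$$\|h\|^*_{\beta/C_1}+|\hat\omega|\le T^{C_1}\gamma,\qquad\|F(u+h,\omega+\hat\omega)\|_{\beta/C_1}\le T^{C_1}\gamma^2 .$$

**Proof.** In this proof $w=O(\gamma^j)$ means $\|e^{\beta(|l|+m)/C}w\|\le T^C\gamma^j$, where $C$ depends only on $d$, $\mu$ and the modes. The constant $C_1$ is the last such $C$.

Powers of $1/\beta$, $1/\varepsilon$ and $N$ are absorbed in $T^C$. So differentiation in $\varphi$ and the passage between $\ell^1$ and $\ell^2$ norms are harmless. Moreover $e^{-\beta_{s+1}N}\le\gamma$, so the part of a function beyond order $N$ gains a factor $\gamma$.

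By Cauchy's estimate, $(u,\omega)$ is $T^{-5}$-close to $(u_s,\omega_s)(\xi_0)$. Hence $|\omega\cdot l|\ge N^{-\tau}$ for $0<|l|\le N$. Let $D^{-1}$ divide these Fourier coefficients by $i\omega\cdot l$ and discard the others.

*Step 1: the normal equation.* We show that for $g=O(\gamma)$ there is $y=O(\gamma)$ with $\mathcal Ny=g+O(\gamma^2)$. Let $\beta'=\beta/C$ be an exponent for which $g$ is estimated.

Put $\mathcal N_*=\mathcal N_s(0)$ at $\xi_0$. By Lemma 3.7, the functional $\mathcal N_*w\mapsto\langle w,g\rangle$, defined for $w$ supported in $\Lambda_N$, is bounded for the weight $e^{-\beta'|l|}$. The Riesz theorem gives a linear operator $\mathcal G$ with
$$1_{\Lambda_N}\mathcal N_*\mathcal G=1_{\Lambda_N},$$
of norm at most $T^2$ for the weight $e^{\beta'|l|}$. For this weight, $1_{\Lambda_N}(\mathcal N-\mathcal N_*)$ has norm at most $T^{-4}$, by Lemma 3.1. A Neumann series then gives $y'$, holomorphic in $\xi$, with
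$$1_{\Lambda_N}(\mathcal Ny'-g)=0,\qquad\|e^{\beta'|l|}y'\|\le2T^2\|e^{\beta'|l|}g\| .$$

We next obtain decay in $m$. Since $j_{\nu,i}\ge m$, there is $C_0$ such that $\|\mathcal D(0)^{-1}\|\le1$ at the sites with $m\ge C_0(1+|l|)$. Put
$$\beta''=\beta'/(1+C_0),\qquad\psi=\beta''\min(|l|+m,N).$$
At those of these sites which lie in $\Lambda_N$, use $y'=\mathcal D^{-1}(g-\mathcal Ry')$ and (6). At all other sites $\psi\le\beta'|l|+C$. Absorbing the small term $\mathcal Ry'$, we get $\|e^\psi y'\|\le T^C\gamma$.

Let $Q$ be the projection on $|l|+m\le N$, and put $y=Qy'$. Then
$$\mathcal Ny-g=-(1-Q)g+(1-Q)\mathcal Ry-Q\mathcal R(1-Q)y' .$$
With exponent $\beta''/2$, each term has norm at most $T^Ce^{-\beta''N/2}\gamma$. This proves the claim.

*Step 2: the tangential equations.* We have $\mathcal E=O(\gamma)$. By (7), $D(U^\top JU)=O(\gamma)$. The mean of $U^\top JU$ is antisymmetric, and it is also symmetric by integration by parts. So it vanishes, and $U^\top JU=O(\gamma)$.

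Let $g=(-\Omega^{-1/2}F,0)$. The function $U^\top g$ is odd in $\varphi$, so it has zero mean. Put
$$p=-(U^\top U)^{-1}D^{-1}(U^\top g).$$
By Step 1 choose $y=O(\gamma)$ with $\mathcal Ny=\Pi\big(g-\mathcal L(JUp)\big)+O(\gamma^2)$. Set
$$w'=JUp+\Pi y,\qquad\varrho=g-\mathcal Lw' .$$
Since $\Pi\mathcal N=\Pi\mathcal L\Pi$, we have $\Pi\varrho=O(\gamma^2)$. Since $U^\top Jw'=D^{-1}(U^\top g)$, (7) gives $U^\top\varrho=O(\gamma^2)$. Finally $\varrho=O(\gamma)$, because $P\mathcal L\Pi$ is bounded.

Write $P\varrho=Ub'+JUb$, with $b,b'=O(\gamma)$. Pairing with $U$ and using $U^\top JU=O(\gamma)$ gives $b'=O(\gamma^2)$. Thus $\varrho=JUb+O(\gamma^2)$.

Let $\hat\omega$ be the mean of $b$, and put $w=w'+UD^{-1}b$. By (7),
$$\mathcal Lw+JU\hat\omega=g+O(\gamma^2).$$

*Step 3: regularity in $x$.* Let $h'=\Omega^{-1/2}w_1$, and eliminate $w_2$ from the last system. With
$$\mathcal S=-\Omega^{-2}(D^2+V),\qquad g'=-F-2D(\hat\omega\cdot\partial_\varphi)u ,$$
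the result is
$$(1-\mathcal S)h'=\Omega^{-2}g'+e,\qquad e=O(\gamma^2).$$
Put $h=\sum_{j=0}^d\mathcal S^j\Omega^{-2}g'+\mathcal S^{d+1}h'$. Then
$$(D^2+\Omega^2+V)h=g'+\Omega^2\mathcal S^{d+1}e .$$
By elliptic regularity, $\mathcal S$ sends functions with values in $H^j$ to functions with values in $H^{j+2}\cap H^1_0$, for $0\le j\le d$. It does so with the usual loss in the weight. So $h$ is $O(\gamma)$ in the starred norm, and $\Omega^2\mathcal S^{d+1}e$ is $O(\gamma^2)$ in the norm based on $H^d$.

Replace $h$ by its even part, and average $(h,\hat\omega)(\xi)$ with the complex conjugate of $(h,\hat\omega)(\bar\xi)$. This preserves the linearized equation and the estimates. Taylor's formula for $F$ concludes the proof. $\square$

**Proof of Lemma 3.3.** Start from $(u_s,\omega_s)$, with $\beta=1/(2M_s)$ and $\gamma=T_s^{-K}$. Each application of Lemma 3.8 replaces $(\beta,\gamma)$ by $(\beta/C_1,\gamma^{3/2})$. After at most $3\log L_{s+1}$ steps, $\gamma\le T_{s+1}^{-K}$. The exponent never falls below
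$$(2M_s)^{-1}L_{s+1}^{-3\log C_1}\ge\beta_{s+1}.$$
The corrections add up to at most $2T_s^{C_1-K}\le T_s^{-K/2}$. This gives stage $s+1$. $\square$

Now put $\mathcal C_\varepsilon=\bigcap_s\mathcal O_s$. Its complement has measure at most $C\varepsilon\sum_sL_s^{-1}\le\varepsilon$.

By (10), $(u_s,\omega_s)$ converges on $\mathcal C_\varepsilon$ to a solution of (2) with the stated estimates. All derivatives in $\varphi$ converge too, because $1/\beta_{s+1}$ is a power of $\log T_s$. Elliptic regularity applied to (2) gives smoothness up to $\partial B$.

The frequency is Diophantine by Lemma 3.6(i) and (10), since the intervals $[L_s,N_s]$ cover all large $R$. It is a bi-Lipschitz function of $\xi$ by (13). Theorem 2.1 is proved.

## 4 Applications

We use Siegel's theorem that $J_\nu$ and $J_{\nu+k}$ have no common positive zero when $\nu\ge0$ is rational and $k\ge1$ is an integer (see [Wat44, §15.28]). It implies that $j_{\nu,i}^2$ is simple among $G$-invariant functions whenever the $G$-invariant spherical harmonics of degree $m$ form a one-dimensional space. Call such a degree *admissible*.

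For $G=O(d-1)$ all degrees are admissible; in the disk the harmonics are $\cos m\vartheta$. Hence every eigenvalue of the ball is available. Finite groups can also be used. For the full tetrahedral group in $\mathbf R^3$, the degree $3$ is admissible, with harmonic $x_1x_2x_3$.

### 4.1 The cubic Klein–Gordon and sine-Gordon equations

Let $a$ be a nonzero constant. This covers
$$u_{tt}-\Delta u+\mu u\pm u^3=0\qquad\text{and}\qquad u_{tt}-\Delta u+\mu\sin u=0 .$$

**Lemma 4.1.** *Fix admissible degrees $m_1,\dots,m_n$, not necessarily distinct. Condition (T) holds if the radial indices $i_1,\dots,i_n$ are chosen successively large enough.*

**Proof.** In a fixed degree, the radial factor of a normalized eigenfunction is $c\,r^{1-d/2}J_\nu(jr)$, with $c^2=2J_{\nu+1}(j)^{-2}\sim\pi j$. Hence $\int\Psi^4$ is comparable to
$$j^{d-2}\int_0^jJ_\nu(t)^4\,t^{3-d}\,dt .$$
This tends to infinity with $j$, logarithmically if $d=2$.

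Suppose that $\Psi_1,\dots,\Psi_{b-1}$ have been chosen with nonzero determinant. As $i_b\to\infty$, we have $|A_{bb}|\to\infty$, while $|A_{cb}|\le2|a|\sup\Psi_c^2$ for $c<b$. So the determinant of order $b$ is nonzero for large $i_b$. $\square$

*Thus, for almost every $\mu>0$, in every dimension $d\ge2$ and for every $n$, these equations have nonradial smooth invariant $n$-tori of arbitrarily small amplitude.*

### 4.2 Nonlinearities depending on $x$

Now fix any distinct modes $\Psi_1,\dots,\Psi_n$ of admissible degrees. Choose a point $x_0\in B$ where none of them vanishes. Let $a_0$ run through $G$-invariant polynomials converging weakly to the invariant probability measure on the orbit of $x_0$. Then
$$\det A(a_0)\longrightarrow(-1)^{n-1}(2n-1)\prod_b\Psi_b(x_0)^4\ne0 .$$
Fix $a_0$ with $\det A(a_0)\ne0$. For any $a$, the polynomial $t\mapsto\det A(a+ta_0)$ is then not identically zero.

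*Thus Corollary 2.1 applies to the given modes for an open and dense set, in the uniform norm, of analytic $G$-invariant coefficients $a$.* When $G$ is trivial and the modes are radial, no symmetry is required of $f$.

## 5 Appendix: Proof of Proposition 2.1

Write $f=\sum_{k\ge3}a_k(x)u^k$. The $a_k$ are holomorphic and bounded by $C^k$ in a fixed complex neighbourhood of $\overline B$. By Bernstein's approximation theorem, $a_k$ is within $C^ke^{-cm}$, in $H^d$, of a polynomial of degree less than $m$. Such a polynomial has no angular component of degree $m$. Hence $\|a_k\|_{\beta_*}\le C^k$ for small $\beta_*>0$. The analyticity of $F$ follows from the algebra property.

We look for formal series
$$u=\varepsilon u^1+\varepsilon^2u^2+\cdots,\qquad\omega=\omega^0+\varepsilon\omega^1+\cdots,$$
where superscripts on $u$ and $\omega$ are indices. We require that $u^j$, $j\ge2$, be even and have no component along the functions $\Psi_b\cos\varphi_b$. At order $\varepsilon^{j+1}$, equation (2) reads
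$$\big((\omega^0\cdot\partial_\varphi)^2+\Omega^2\big)u^{j+1}-2\sum_b\omega_b^0\,\omega_b^j\sqrt{\xi_b}\,\Psi_b\cos\varphi_b=g^j .\tag{19}$$
Here $g^j$ is an even trigonometric polynomial in $\varphi$, determined by the previous terms, and $\|g^j\|_{\beta_*}<\infty$.

By (NR), (D) and the simplicity of the $z_b^2$, the kernel of $(\omega^0\cdot\partial_\varphi)^2+\Omega^2$ on even trigonometric polynomials is spanned by the $\Psi_b\cos\varphi_b$. The projection of (19) on this kernel determines $\omega^j$. The remaining part determines $u^{j+1}$. Indeed, for each of the finitely many $l$ involved, the inverse of $\Omega^2-(\omega^0\cdot l)^2$ on the complement of its kernel is bounded from $H^d$ to $H^{d+2}\cap H^1_0$ and preserves the degree. So $\|u^{j+1}\|^*_{\beta_*}<\infty$. All the terms are holomorphic for ${\rm Re}\,\xi_b>0$ and real for real $\xi$.

We have $g^1=0$, so $u^2=0$ and $\omega^1=0$. Next, $g^2=-a\,(u^1)^3$, and its coefficient along $\Psi_b\cos\varphi_b$ is $-\frac34\sqrt{\xi_b}\,(A\xi)_b$. Therefore $\omega^2=A'\xi$. Truncating the two series at a sufficiently high order gives $(u_0,\omega_0)$. $\square$
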